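# Finite group actions on K-theory that do not lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lifting problem asks whether every action of a group on the K-theory of a UCT Kirchberg algebra comes from an action on the algebra. We answer it negatively: an action of the quaternion group on $K_0=\mathbb Z^4$, with $K_1=0$, is not induced by an action on any C\*-algebra. Lifting fails for every countable group with a noncyclic subgroup of order 8, both for Kirchberg algebras and for simple AF algebras. Conversely, lifting to Kirchberg algebras always succeeds for finite groups whose Sylow subgroups are cyclic or Klein four-groups. In particular, we determine which finite 2-groups have the lifting property.

## 1. Introduction

All C\*-algebras are separable, and Kirchberg algebras are assumed to satisfy the UCT. The invariant $K_*(A)$ includes the class of the unit when $A$ is unital. For a Kirchberg algebra, the Kirchberg–Phillips theorem [Rø] shows that
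$$\operatorname{Aut}(A)\to\operatorname{Aut}(K_*(A))$$
is onto. Say that a group $G$ has the *lifting property* if, for every Kirchberg algebra $A$, every action of $G$ on $K_*(A)$ is induced by an action on $A$.

The **Lifting Problem**, as stated by Katsura [Ka], asks whether every group has this property. His **Splitting Problem** asks whether the surjection above splits.

### Previous results

Lifting was known in the following cases.

- $G=C_2$ and $[1_A]=0$, by Benson, Kumjian and Phillips [BKP].
- $G$ of prime order, by Spielberg [Sp].
- $G$ finite with all Sylow subgroups cyclic, by Katsura [Ka]. This was the largest class of finite groups known to have the lifting property.
- $G$ finite, under strong hypotheses on the module or the algebra: complete cohomological triviality (Izumi [Iz]), or absorption of the UHF algebra $M_{|G|^\infty}$ (Barlak and Szabó [BS]; see also [CGSTW, Corollary 9.14]).

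Carrión, Gabe, Schafhauser, Tikuisis and White pose the problem for unital classifiable algebras [CGSTW, Question 9.12]. They record that it is open even for finite groups acting on Kirchberg algebras. To my knowledge no counterexample was known. The classification theorems for actions [GS, Ga] use equivariant KK-theory and do not determine which actions on K-theory occur.

### New results

Let $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$ act by left multiplication on the root lattice
$$\mathsf D=\{a+bi+cj+dk:\ a,b,c,d\in\mathbb Z,\ a+b+c+d\text{ even}\}\cong\mathbb Z^4 .$$

**Theorem A.** *If $Q_8$ acts on a C\*-algebra $A$ with $K_1(A)=0$, then $\mathsf D$ is not a direct summand of the $\mathbb ZQ_8$-module $K_0(A)$.*

Thus both problems have negative answers. For $n\ge4$, let $A$ be the unital Kirchberg algebra with $(K_0,[1],K_1)=(\mathbb Z^n,0,0)$. Then $\operatorname{Aut}(A)\to GL_n(\mathbb Z)$ does not split, even over a subgroup of order 8. Hence K-theory has no functorial right inverse on Kirchberg algebras, even if only isomorphisms are allowed as morphisms.

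**Theorem B.**

1. *Let $G$ be a countable group with a noncyclic subgroup of order 8. Then $G$ does not have the lifting property. There are both unital and stable counterexamples. There is also a simple unital AF algebra with unique trace, and an action of $G$ on its Elliott invariant, that does not lift.*
2. *Let $G$ be a finite group each of whose Sylow subgroups is cyclic or isomorphic to $C_2\times C_2$. Then $G$ has the lifting property.*

**Corollary C.** *Let $G$ be a finite group whose Sylow subgroups of odd order are cyclic, for example a 2-group. Then $G$ has the lifting property if and only if its Sylow 2-subgroups are cyclic or isomorphic to $C_2\times C_2$.*

*The symmetric group $S_n$ has the lifting property exactly for $n\le3$, and the alternating group $A_n$ exactly for $n\le5$.*

I do not decide the finite groups that have a noncyclic Sylow subgroup of odd order but no noncyclic subgroup of order 8. Nor do I address cyclic groups acting on AF algebras.

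### Method

The starting point is the work of Dadarlat and Pennig [DP2]. They let automorphisms act on the K-theory *spectrum*. They realize the unit $-1$ by the grading automorphism of a Clifford algebra, which reverses a suspension coordinate. These signs interact with the next homotopy group: Clifford bundles multiply with a correction term $\beta(w\cup w')$.

In rank one, this correction is absorbed by a Dixmier–Douady class. We show that in higher rank the underlying $k$-invariant obstructs the existence of an action.

The use of cohomology operations to rule out modules goes back to the work of Carlsson [Ca] and Benson–Habegger [BH] on Steenrod's problem. The formalism of Section 2 is an analogue of the weak liftings of Auslander, Ding and Solberg [ADS]. The positive part uses coflasque resolutions, as in [CS] and in Katsura's work.

## 2. The obstruction

Let $G$ be a discrete group. A *lattice* is a $\mathbb ZG$-module that is free of finite rank over $\mathbb Z$. We write $\Sigma$ for the shift in a triangulated category, $\rho$ or a bar for reduction mod 2, and $\beta$ for the integral Bockstein.

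We use three standard facts.

**(F1)** There is a functor $A\mapsto K(A)$ from C\*-algebras to $KU$-module spectra with $\pi_*K(A)=K_*(A)$. One model has $n$th space $\hom_{\rm gr}(C_0(\mathbb R),A\otimes(\mathbb C\ell_1\otimes\mathcal K)^{\otimes n})$; see [DEKM, DP1].

**(F2)** Let $ku$ be connective K-theory, with $\pi_*ku=\mathbb Z[t]$ and $|t|=2$. Then $ku/t=H\mathbb Z$, and the first $k$-invariant of $ku$ is $\beta Sq^2\rho$ [Ad]. That of $ku/2$ is Milnor's derivation
$$Q_1=Sq^1Sq^2+Sq^2Sq^1 .$$
Indeed, this is the only operation of degree 3 compatible with the maps $ku\to ku/2\to\Sigma ku$.

**(F3)** The homotopy category of $\operatorname{Fun}(BG,\operatorname{Mod}_{H\mathbb Z})$ is the derived category $D(\mathbb ZG)$; see [Lu, §7.1].

Let $F=H\mathbb Z\otimes_{ku}-$, let $U$ be its right adjoint (restriction of scalars), and put $E=FU$. We apply these functors objectwise to modules with $G$-action.

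The functor $E$ is given by the $H\mathbb Z$-bimodule $H\mathbb Z\otimes_{ku}H\mathbb Z$. By (F2), its homotopy is $\mathbb Z$ in degrees 0 and 3 and zero otherwise. So the fibre of the multiplication map to $H\mathbb Z$ has the single homotopy group $\pi_3=\mathbb Z$. A module over a connective ring spectrum with only one homotopy group is determined by that group as a $\pi_0$-module [Lu, 7.1.1.13]. Hence this fibre is the bimodule $\Sigma^3H\mathbb Z$.

We obtain a natural exact triangle in $D(\mathbb ZG)$,
$$\Sigma^3Y\xrightarrow{\ \iota\ }EY\xrightarrow{\ \epsilon\ }Y\xrightarrow{\ \theta_Y\ }\Sigma^4Y, \tag{2.1}$$
where $\epsilon$ is the counit.

**Definition.** A *connection* on $Y$ is a morphism $s\colon Y\to EY$ with $\epsilon s=\mathrm{id}$.

A connection exists if and only if $\theta_Y=0$. Connections pass to shifts, to direct summands and to restrictions to subgroups. If $X$ is a $ku$-module with $G$-action, then $FX$ has the *canonical connection* $F(u_X)$, where $u_X\colon X\to UFX$ is the unit.

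**Proposition 2.1.** *If $G$ acts on $A$ and $K_1(A)=0$, then every direct summand of the $\mathbb ZG$-module $K_0(A)$ has a connection.*

*Proof.* By (F1), the connective cover $X$ of $K(A)$ is a $ku$-module with $G$-action, and $\pi_*X=K_0(A)[t]$. So $FX=X/t$ is the module $K_0(A)$ placed in degree zero. ∎

Let $Y,Y'$ have connections $s,s'$. Then $\iota$ is split injective. For $f\colon Y\to Y'$ we can therefore define $df\colon Y\to\Sigma^3Y'$ by
$$\iota\circ df=Ef\circ s-s'\circ f .$$
Applied to shifts, this gives additive maps $d\colon\operatorname{Ext}^n(Y,Y')\to\operatorname{Ext}^{n+3}(Y,Y')$.

**Lemma 2.2.**

1. *$d(gf)=\pm\,dg\circ f\pm g\circ df$.*
2. *$d$ commutes with restriction to, and transfer from, subgroups of finite index.*
3. *For canonical connections, $d(F\phi)=0$ for every equivariant map $\phi$ of $ku$-modules.*

*Proof.* For (1), write
$$E(gf)s-s''gf=Eg\,(Ef\,s-s'f)+(Eg\,s'-s''g)f$$
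and use the naturality of $\iota$. Signs come only from shifts and will never matter.

For (2), $E$ is an exact functor applied objectwise. It therefore commutes with restriction and induction, and with the units and counits of both adjunctions between them. So $E(\operatorname{tr}f)=\operatorname{tr}(Ef)$. Transfer also commutes with composition with the $G$-morphisms $s,s',\iota$. The same applies to restriction.

Part (3) is the naturality of $u$. ∎

Let $v\in H^1(G,\mathbb F_2)$, and let $\sigma_v$ be the corresponding real one-dimensional representation. Put
$$X_v=ku\wedge S^{\sigma_v-1}.$$
This is the Clifford sign twist of [DP2], in which $G$ acts by reversing a suspension coordinate. The object $FX_v$ is the sign module $\mathbb Z_v$. We always give $\mathbb Z_v$, $\mathbb Z=F(ku)$ and $\mathbb F_2=F(ku/2)$ their canonical connections.

**Lemma 2.3.** *For $\xi\in\operatorname{Ext}^n(\mathbb Z_v,\mathbb F_2)=H^n(G,\mathbb F_2)$ we have*
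$$d\xi=Q_1\xi+v^3\xi .$$
*For $\zeta\in\operatorname{Ext}^n(\mathbb Z_v,\mathbb Z)=H^n(G,\mathbb Z_v)$ we have $\overline{d\zeta}=Q_1\bar\zeta+v^3\bar\zeta$.*

*Proof.* Put $X'=\Sigma^nku/2$ and consider the triangle
$$\Sigma^2X'\xrightarrow{t}X'\xrightarrow{u}UFX'\xrightarrow{\partial}\Sigma^3X' .$$
Let $\tilde\xi\colon X_v\to UFX'$ be adjoint to $\xi$. By definition, $\iota\,d\xi=F\tilde\xi-Fu\circ\xi$.

The map $F\partial$ kills $Fu$. Since $Fu$ splits $\epsilon$, the composite $F\partial\circ\iota$ is an automorphism of $\Sigma^{n+3}\mathbb F_2$, and hence the identity. Thus $d\xi=F(\partial\tilde\xi)$. Its adjoint is $u\partial\tilde\xi$, and $u\partial=Q_1$ by (F2).

Now $\tilde\xi$ is the class $\xi\tau$ on the Thom spectrum $BG^{\sigma_v-1}$, where $\tau$ is the Thom class. We have $Sq^1\tau=v\tau$ and $Sq^2\tau=0$, so $Q_1\tau=Sq^2(v\tau)=v^3\tau$. This proves the first formula. The second follows because $\mathbb Z\to\mathbb F_2$ is induced by $ku\to ku/2$. ∎

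### The stable category

Let $G$ be finite. Let $\underline D(G)$ be the bounded derived category of finitely generated $\mathbb ZG$-modules modulo perfect complexes. By Buchweitz's theorem [Bu], every object is isomorphic to a lattice, and morphisms between lattices are given by Tate cohomology. We write $\hat H^n(G,Y)=\operatorname{Hom}(\mathbb Z,\Sigma^nY)$ in this category.

By (2.1), $E$ preserves both bounded finitely generated complexes and perfect complexes. So (2.1), the definition of $d$, and Lemma 2.2 descend to $\underline D(G)$. To find a lattice without a connection, it suffices to find an object of $\underline D(G)$ without one.

## 3. The quaternion group: proof of Theorem A

Let $G=Q_8$ and $Z=\{\pm1\}$. Let $\mathbb Z^-$ be the sign module of $Z$, with character $w$. Put
$$L=\mathbb Z\oplus\mathbb Zi\oplus\mathbb Zj\oplus\mathbb Zk=\operatorname{Ind}_Z^G\mathbb Z^- .$$
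The sum of the coordinates mod 2 gives an exact triangle
$$\mathsf D\xrightarrow{\ \lambda\ }L\xrightarrow{\ f\ }\mathbb F_2\xrightarrow{\ \delta\ }\Sigma\mathsf D .$$
Give $L=F(\operatorname{Ind}_Z^GX_w)$ its canonical connection.

By Proposition 2.1, it suffices to show that $\mathsf D$ has no connection. Suppose it has one. Differentiating $f\lambda=0$ gives $df\circ\lambda=\pm f\circ d\lambda$. Since $\delta f=0$, we get
$$\delta\circ df\circ\lambda=0\quad\text{in }H^4(G,\operatorname{End}_{\mathbb Z}\mathsf D). \tag{3.1}$$
We show that this class is in fact nonzero.

Let $e$ generate $H^4(G,\mathbb Z)\cong\mathbb Z/8$. Multiplication by $e$ is the periodicity isomorphism in Tate cohomology, and $\operatorname{res}e$ generates $H^4(Z,\mathbb Z)$ [Br, VI.9].

**Step 1: computing $df$.** Let $\mu\colon\mathbb Z^-\to L$ be the inclusion of the real axis, and let $\operatorname{Re}\colon L\to\mathbb Z^-$ be the real part. Then $\operatorname{tr}_Z^G(\mu\circ\operatorname{Re})=\mathrm{id}_L$, and $d\mu=0$ by Lemma 2.2(3).

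The map $f\mu$ is the class $1\in H^0(Z,\mathbb F_2)$. Lemma 2.3 gives
$$\kappa:=df\circ\mu=d(f\mu)=w^3\neq0\quad\text{in }\operatorname{Ext}^3_Z(\mathbb Z^-,\mathbb F_2).$$
Therefore $df=\operatorname{tr}_Z^G(\kappa\circ\operatorname{Re})$.

**Step 2: the class (3.1) equals $2e\cdot\mathrm{id}$.** As $Z$-modules, $\mathsf D$ and $L$ are sums of copies of $\mathbb Z^-$. The long exact sequence for $\operatorname{Ext}_Z(\mathbb Z^-,-)$ therefore contains
$$0\to\operatorname{Ext}_Z^3(\mathbb Z^-,\mathbb F_2)\xrightarrow{\ \delta\ }\mathsf D/2\mathsf D\to L/2L .$$
The kernel of the last map is $2L/2\mathsf D$, generated by the quaternion $2$. So $\delta\kappa=\operatorname{res}(e)\cdot\nu$, where $\nu\colon\mathbb Z^-\to\mathsf D$ sends $1$ to $2$. Hence
$$\delta\circ df\circ\lambda=e\cdot\operatorname{tr}_Z^G(\nu\circ\operatorname{Re}\circ\lambda).$$
This transfer sends $x$ to $\sum_{g\in\{1,i,j,k\}}2\operatorname{Re}(g^{-1}x)\,g=2x$, as claimed.

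**Step 3: $2e\cdot\mathrm{id}\ne0$.** By periodicity, we must show that $2\,\mathrm{id}$ is not a norm $\sum_{g\in G}g\phi g^{-1}$ with $\phi\in\operatorname{End}_{\mathbb Z}\mathsf D$.

The dual lattice of $\mathsf D$ is the Hurwitz order
$$\mathcal H=L\cup\big(L+\tfrac12(1+i+j+k)\big).$$
The lattice $\mathsf D$ consists of the elements $x\in\mathcal H$ with $|x|^2$ even, so $\mathcal H\mathsf D\subseteq\mathsf D$.

Every $\phi$ is a sum of maps $x\mapsto\operatorname{Re}(xh)\,m$ with $h\in\mathcal H$ and $m\in\mathsf D$. The norm of such a map is
$$x\longmapsto\sum_{g\in G}\operatorname{Re}(g^{-1}xh)\,gm=2x\,hm .$$
So every norm has the form $x\mapsto2xm'$ with $m'\in\mathsf D$. Since $1\notin\mathsf D$, the map $2\,\mathrm{id}$ is not a norm. This contradicts (3.1) and proves Theorem A. ∎

## 4. The other noncyclic groups of order 8

### 4.1 The group $C_2^3$ and the dihedral group

**Lemma 4.1.** *Let $G$ be finite. Let $x\in H^1(G,\mathbb F_2)$ and $\zeta\in H^3(G,\mathbb Z_x)$ satisfy $x\bar\zeta\neq0$. If the cone $Y$ of $\zeta\colon\Sigma^{-3}\mathbb Z_x\to\mathbb Z$ has a connection in $\underline D(G)$, then*
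$$Q_1\bar\zeta+x^3\bar\zeta=\bar c\,\bar\zeta\quad\text{for some }c\in H^3(G,\mathbb Z).$$

*Proof.* Let $q\colon\mathbb Z\to Y$ be the canonical map, and consider the exact sequence
$$H^3(G,\mathbb Z)\xrightarrow{q}\hat H^3(G,Y)\to H^1(G,\mathbb Z_x)\xrightarrow{\zeta}H^4(G,\mathbb Z).$$
The group $H^1(G,\mathbb Z_x)$ has order 2, and its generator reduces to $x$. So the last map is injective, and $dq=qc_1$ for some $c_1\in H^3(G,\mathbb Z)$.

Differentiating $q\zeta=0$ gives $q(d\zeta\pm c_1\zeta)=0$. Hence $d\zeta\pm c_1\zeta=\zeta c_2$ for some $c_2\in\operatorname{Ext}^3(\mathbb Z_x,\mathbb Z_x)=H^3(G,\mathbb Z)$. Reduce mod 2 and apply Lemma 2.3. ∎

Let $\beta_x\colon H^2(G,\mathbb F_2)\to H^3(G,\mathbb Z_x)$ be the twisted Bockstein. Its reduction is $Sq^1+x$. Recall that $Q_1\ell=\ell^4$ for classes $\ell$ of degree one.

**The group $C_2^3$.** Here $H^*(G,\mathbb F_2)=\mathbb F_2[x,y,z]$. Take $\zeta=\beta_x(x^2+yz)$. Then
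$$\bar\zeta=x^3+yz(x+y+z),$$
$$Q_1\bar\zeta+x^3\bar\zeta=yz(x+y+z)(x+y)(y+z)(x+z).$$
Clearly $x\bar\zeta\ne0$. If $\bar\zeta$ divided the second polynomial, it would be a product of three distinct linear forms. Since $\bar\zeta\equiv x^3\pmod z$, each of these forms would be $x$ or $x+z$, which is impossible. So the cone of $\zeta$ has no connection.

**The dihedral group of order 8.** Here
$$H^*(G,\mathbb F_2)=\mathbb F_2[x,y,w]/(xy),\qquad |x|=|y|=1,\quad|w|=2,\quad Sq^1w=(x+y)w,$$
and $H^3(G,\mathbb Z)=\{0,\beta w\}$; see [AM]. It follows that $Q_1w=(x+y)w^2+(x^3+y^3)w$.

Take $\zeta=\beta_x(x^2+w)$. Then
$$\bar\zeta=x^3+yw,\qquad x\bar\zeta=x^4\ne0,\qquad Q_1\bar\zeta+x^3\bar\zeta=y^2w^2 .$$
The possible values of $\bar c\,\bar\zeta$ are $0$ and $x^4w+y^2w^2$. Neither equals $y^2w^2$, so the cone of $\zeta$ has no connection.

### 4.2 The group $C_4\times C_2$

Let $G=C_4\times C_2$, and let $V=C_2\times C_2$ be its Klein four-subgroup. Restriction and transfer refer to $V\le G$.

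**Cohomology.** Let $a,b\in H^2(G,\mathbb Z)$ be the generators coming from $C_4$ and $C_2$. We use the same letters for their restrictions. Then
$$H^*(V,\mathbb Z)=\mathbb Z[a,b,\gamma]/(2a,2b,2\gamma,\gamma^2-\Delta),\qquad|\gamma|=3,\quad\Delta=ab(a+b).$$
In $H^*(V,\mathbb F_2)=\mathbb F_2[t_1,t_2]$, the classes $a,b,\gamma$ reduce to $t_1^2$, $t_2^2$ and $t_1^2t_2+t_1t_2^2$.

Put $c=\operatorname{tr}\gamma$, so that $\operatorname{res}c=2\gamma=0$. The class $\operatorname{tr}t_1$ is the generator coming from $H^1(C_4,\mathbb F_2)$, and $\bar c=\bar b\operatorname{tr}t_1$. So the classes $a^mb^nc$ have linearly independent reductions. The Künneth formula gives
$$H^{\rm even}(G,\mathbb Z)=\mathbb Z[a,b]/(4a,2b),\qquad H^{2k+1}(G,\mathbb Z)\cong(\mathbb Z/2)^k .$$
By counting, $H^{\rm odd}(G,\mathbb Z)=\mathbb F_2[a,b]\,c$.

Reduction is injective on $H^5(G,\mathbb Z)$ and on $H^6(V,\mathbb Z)$. Lemma 2.3 therefore gives
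$$da=db=0,\qquad d\gamma=\gamma^2=\Delta .$$

Write $h_G(Y)=\hat H^*(G,Y)[\Delta^{-1}]$, and define $h_V(Y)$ likewise. These are graded modules over $R=\mathbb F_2[a,b,\Delta^{-1}]$, and
$$h_G(\mathbb Z)=R\oplus Rc,\qquad h_V(\mathbb Z)=S:=R\oplus R\gamma .$$
The ring $S$ is a domain in which $\gamma$ is a unit. A connection on $Y$ induces $R$-linear maps $d$ on $h_G(Y)$ and $h_V(Y)$. Put $\pi=a^2+ab+b^2$, a nonzero nonunit of $R$.

**The object.** Let $P=\Sigma^4\mathbb Z\oplus\mathbb Z[G/V]\oplus\Sigma^{-7}\mathbb Z$. Its three summands carry tautological classes
$$x\in\hat H^{-4}(G,P),\qquad y\in\hat H^0(V,P),\qquad z\in\hat H^7(G,P).$$
The classes $r_1=\pi x-\operatorname{tr}y$ and $r_2=\operatorname{res}z-\pi\gamma y$ define a morphism
$$P'=\mathbb Z\oplus\Sigma^{-7}\mathbb Z[G/V]\longrightarrow P .$$
Let $Y$ be its cone.

Put $N=\operatorname{res}\circ\operatorname{tr}$. The $S$-module $h_V(P)$ is free on $\operatorname{res}x,\ y,\ Ny,\ \operatorname{res}z$. An $S$-basis of $h_V(P')$ maps to
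$$\operatorname{res}r_1=\pi\operatorname{res}x+Ny,\qquad r_2=\operatorname{res}z+\pi\gamma y,\qquad Nr_2=\pi\gamma Ny .$$

The $R$-module $h_G(P)$ is free on $x,\ cx,\ z,\ cz,\ \operatorname{tr}y,\ \operatorname{tr}(\gamma y)$. An $R$-basis of $h_G(P')$ maps to
$$r_1=\pi x+\operatorname{tr}y,\qquad cr_1=\pi cx,$$
$$\operatorname{tr}r_2=\pi\operatorname{tr}(\gamma y),\qquad\operatorname{tr}(\gamma r_2)=cz+\pi\Delta\operatorname{tr}y .$$

Both lists are linearly independent. The long exact sequences therefore give
$$h_V(Y)=Sy\oplus(S/\pi^2)\operatorname{res}x,$$
$$h_G(Y)=Rx\oplus Rz\oplus(R/\pi)\,cx\oplus(R/\pi)\operatorname{tr}(\gamma y).$$
In particular, the even part of $h_G(Y)$ is $Rx$.

**The contradiction.** Suppose $Y$ has a connection. Since $dy$ has odd degree,
$$dy=\gamma(\alpha y+\alpha'\operatorname{res}x)\qquad\text{for some }\alpha,\alpha'\in R .$$
Differentiating $\pi x=\operatorname{tr}y$ gives
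$$\pi\,dx=\alpha\operatorname{tr}(\gamma y)+\alpha'cx,$$
so $\alpha\in\pi R$.

Differentiating $\operatorname{res}z=\pi\gamma y$ gives
$$\operatorname{res}dz=\pi\Delta\big((1+\alpha)y+\alpha'\operatorname{res}x\big).$$
But $dz$ has even degree and so lies in $Rx$. Hence $\alpha=1$. This contradicts $\alpha\in\pi R$, so $Y$ has no connection.

## 5. Proof of Theorem B(1)

Let $H\le G$ be noncyclic of order 8. There are four such groups, and Sections 3 and 4 give an $H$-lattice $M$ without a connection for each.

Put $N=\mathbb ZG\otimes_{\mathbb ZH}M$. This is a countable free abelian group, of finite rank if $G$ is finite. It contains $M$ as a direct summand over $H$. By Proposition 2.1 applied to $H$, no $G$-C\*-algebra with $K_1=0$ has $N$ as a direct summand of $K_0$.

For Kirchberg algebras, take the stable algebra with K-theory $(N,0)$ and the unital algebra with K-theory $(N,0,0)$. In both cases the action on K-theory does not lift.

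For AF algebras, give $\mathbb Q\oplus N$ the positive cone $\{(q,n):q>0\}\cup\{0\}$ and the order unit $(1,0)$. This is a countable simple dimension group with a unique state. By [EHS], it is the invariant of a simple unital AF algebra with unique trace. Let $G$ act trivially on $\mathbb Q$ and in the given way on $N$. This action preserves the order and the unit, and it does not lift. ∎

In these examples $K_0$ is torsion-free and $K_1=0$. In the AF case the trace also has dense range on $K_0$. So in the unital examples the actions extend to the total invariant used in [CGSTW, Question 9.12].

**Remark.** Lifting also fails for some torsion-free groups. The finite form of the Kan–Thurston theorem [BDH] gives a group $\Gamma$ with finite classifying space and an acyclic map $B\Gamma\to S^7/Q_8$. Then
$$H^4(Q_8,\operatorname{End}\mathsf D)\to H^4(\Gamma,\operatorname{End}\mathsf D)$$
is an isomorphism. Since $\theta$ commutes with pullback, $\theta_{\mathsf D}$ remains nonzero over $\Gamma$, and Proposition 2.1 applies.

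## 6. Proof of Theorem B(2)

Katsura's proof rests on the following result [Ka, Theorem 1.6]:

> If a finite group has cyclic Sylow subgroups, then every countable module $M$ has a resolution $0\to P'\to P''\to M\to0$ by countable permutation modules.

As he notes, this fails for every other finite group. We allow one more building block.

Let $G$ be finite. Let $\Lambda$ be a finite connected graph with a free $G$-action, for example a Cayley graph, and put $W=H_1(\Lambda)$. There is an exact sequence
$$0\to W\to C_1(\Lambda)\to C_0(\Lambda)\to\mathbb Z\to0$$
whose middle terms are free. So $W\cong\Sigma^{-2}\mathbb Z$ in the stable category of every subgroup.

Call a module *special* if it is a countable direct sum of modules of the forms $\mathbb Z[G/H]$ and $\mathbb Z[G/H]\otimes W$. Call a module $C$ *coflasque* if it is free over $\mathbb Z$ and $H^1(H,C)=0$ for all $H\le G$.

### 6.1 Coflasque modules for the Klein four-group

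For finitely generated modules, compare the next result with [CS]. We need it in countable rank.

**Proposition 6.1.** *Let $V=C_2\times C_2$, with subgroups $H_1,H_2,H_3$ of order 2. Let $W$ be a $V$-lattice stably isomorphic to $\Sigma^{-2}\mathbb Z$. Every countable coflasque $V$-module $C$ is a direct summand of a countable sum of copies of $\mathbb ZV$, $\mathbb Z$, $W$ and the $\mathbb Z[V/H_i]$.*

*Proof.* We work in the triangulated stable category of $\mathbb Z$-free $V$-modules, with morphism groups
$$[C,C']=\hat H^0(V,\operatorname{Hom}_{\mathbb Z}(C,C')).$$
A stably zero endomorphism of $C$ factors through the countable free module $\mathbb ZV\otimes C$. So it suffices to show that $C$ is stably isomorphic to a sum of the listed modules.

**Step 1: splitting off summands.** Let $T$ be one of $\mathbb Z$, $W$, $\mathbb Z[V/H_i]$. The ring $[T,T]$ is $\mathbb Z/4$ in the first two cases and $\mathbb F_2[V/H_i]$ otherwise. Let $\omega$ be its unique nonzero nonunit.

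Choose maps $f_n\in[T,C]$, indexed by a countable set $I$, such that the $f_n\omega$ form an $\mathbb F_2$-basis of $[T,C]\omega$. They define $f\colon T^{(I)}\to C$. The induced map $[T,T^{(I)}]\to[T,C]$ is injective, because it is injective on the socle.

Tate duality [Br, VI.7], with values in the divisible group $(\mathbb Q/\mathbb Z)^{(I)}$, gives natural isomorphisms
$$[C,T^{(I)}]\cong\hat H^{-1}\big(V,\operatorname{Hom}(T^*\otimes C,(\mathbb Q/\mathbb Z)^{(I)})\big)\cong\operatorname{Hom}\big([T,C],(\mathbb Q/\mathbb Z)^{(I)}\big)$$
for every $\mathbb Z$-free module $C$. Hence $f^*\colon[C,T^{(I)}]\to[T^{(I)},T^{(I)}]$ is onto, and $f$ is split injective. So stably $C\cong T^{(I)}\oplus C'$, with $[T,C']\omega=0$.

Do this for the five lattices $T$ in turn, and replace $C$ by the remaining summand, which is still coflasque. Writing $h^n=\hat H^n(V,C)$, we now have
$$2h^0=0,\qquad2h^2=0,\qquad\operatorname{res}\circ\operatorname{tr}=0\ \text{ on each }\hat H^0(H_i,C). \tag{6.1}$$
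It remains to show that this $C$ is projective.

**Step 2: two exact sequences.** Let $V$ act on the surface of the octahedron by the half-turns about its three axes. It acts freely on edges and faces, and the vertex orbits are the $V/H_i$. The cellular cochain complex gives a triangle
$$\mathbb Z\to\textstyle\bigoplus_i\mathbb Z[V/H_i]\to\Sigma^{-2}\mathbb Z\xrightarrow{\gamma}\Sigma\mathbb Z .$$
Tensoring with $C$ yields an exact sequence
$$h^{n-3}\xrightarrow{\gamma}h^n\xrightarrow{\operatorname{res}}\textstyle\bigoplus_i\hat H^n(H_i,C)\to h^{n-2}\xrightarrow{\gamma}h^{n+1}. \tag{6.2}$$
By Frobenius reciprocity, the image of the third map consists of sums of transfers from the $H_i$.

Next let $a,b\in H^2(V,\mathbb Z)$ be the Chern classes of two distinct nontrivial characters. Through these characters $V$ acts freely on $S^1\times S^1$. Up to shift, $\operatorname{cone}(a)\otimes\operatorname{cone}(b)$ is the chain complex of this torus, so it is stably zero. This gives a triangle
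$$\Sigma^{-2}\mathbb Z\xrightarrow{(a,b)}\mathbb Z^2\to\Sigma^2\mathbb Z\xrightarrow{\eta}\Sigma^{-1}\mathbb Z$$
and an exact sequence
$$(h^n)^2\to h^{n+2}\xrightarrow{\eta}h^{n-1}\xrightarrow{(a,b)}(h^{n+1})^2. \tag{6.3}$$

For any coflasque module, $\hat H^3(H_i,C)\cong\hat H^1(H_i,C)=0$. So $h^3=\gamma h^0$ by (6.2), and the kernel of $(a,b)$ on $h^0$ is $\eta\gamma h^0$ by (6.3). For the module $\mathbb Z$, this kernel is $\{0,2\}\subset\mathbb Z/4$. Therefore $\eta\gamma=2$ in $\hat H^0(V,\mathbb Z)$.

**Step 3: vanishing.** Return to $C$ satisfying (6.1). Since $h^1=0$, sequence (6.3) shows that $\eta\colon h^3\to h^0$ is injective and $\eta\colon h^2\to h^{-1}$ is onto. It follows that:

- $\eta h^3=\eta\gamma h^0=2h^0=0$. So $h^3=0$, and $(a,b)$ is injective on $h^0$.
- $\gamma h^{-1}=\gamma\eta h^2=2h^2=0$. So restriction to the three $H_i$ is jointly injective on $h^2$.

Let $\xi\in h^0$. Since $h^3=0$, sequence (6.2) shows that $\xi$ is a sum of transfers from the $H_i$. By (6.1) and the double coset formula, $\xi$ restricts to zero on every $H_i$. So do $a\xi$ and $b\xi$. Hence $a\xi=b\xi=0$, and so $\xi=0$.

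Thus $h^0=h^1=0$. A $\mathbb Z$-free module over a finite $p$-group with two consecutive vanishing Tate groups is projective [Br, VI.8]. ∎

**Proposition 6.2.** *Let $G$ be as in Theorem B(2), and let $M$ be a countable $G$-module. There is an exact sequence*
$$0\to N\to P\oplus N\to M\to0$$
*in which $N$ is special, $P$ is a countable permutation module, and $P^G\to M^G$ is onto.*

*Proof.* Let $P=\bigoplus_{H\le G}\bigoplus_{m\in M^H}\mathbb Z[G/H]$, and let $C$ be the kernel of the natural map $P\to M$. For every $H$, the map $P^H\to M^H$ is onto and $H^1(H,P)=0$. So $C$ is coflasque.

Let $G_p$ be a Sylow subgroup. Suppose first that it is cyclic. Choose Katsura's resolution $0\to P'\to P''\to M\to0$ over $G_p$. Every extension of a permutation module by a coflasque module splits, by Shapiro's lemma. Applying this twice to the pullback $P\times_MP''$ gives $C\oplus P''\cong P\oplus P'$ over $G_p$. If instead $G_p\cong C_2\times C_2$, Proposition 6.1 applies. In both cases $\operatorname{Ind}_{G_p}^GC$ is a summand of a special module.

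The indices $[G:G_p]$ have greatest common divisor 1, so $C$ is a summand of $\bigoplus_p\operatorname{Ind}_{G_p}^GC$. Hence $C$ is a summand of a special module $N_0$.

Put $N=N_0^{(\mathbb N)}$. The Eilenberg swindle gives $C\oplus N\cong N$. Adding $N$ to the first two terms of $0\to C\to P\to M\to0$ gives the required sequence. ∎

### 6.2 Realizing special modules and their maps

The category $KK^G$ is triangulated and has countable direct sums [MN]. We work in the equivariant bootstrap class $\mathcal B_G$ of [DEM]. It is a localizing subcategory, closed under tensor products, and it contains the algebras $C(G/H)$. Its objects are $KK^G$-equivalent to actions on type I algebras. The $C(G/H)$ are self-dual, and objects built from them by finitely many exact triangles are dualizable.

Let $O=(\Lambda\times[0,\infty))/(\Lambda\times0)$ be the open cone on $\Lambda$. It is the union of the apex, one ray for each vertex, and one open 2-cell for each edge. So $C_0(O)$ has a dual $B\in\mathcal B_G$. Dualizing the two extensions given by this filtration, and using Bott periodicity, gives exact triangles
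$$B\to P_1\to J\to\Sigma B,\qquad J\to P_0\to\mathbb C\to\Sigma J .$$
Here $P_0$ and $P_1$ are the algebras of functions on the vertices and on the edges. On K-theory these triangles give the augmented chain complex of $\Lambda$. Thus $K_0(B)=W\subseteq K_0(P_1)$ and $K_1(B)=0$.

Realize each special module $N$ by the corresponding direct sum $A(N)$ of algebras $C(G/H)$ and $C(G/H)\otimes B$.

**Lemma 6.3.** *Every $G$-map $N\to N'$ between special modules is induced by an element of $KK^G(A(N),A(N'))$.*

*Proof.* $KK^G$ turns countable sums in the first variable into products. Each of the given summands of $N$ maps into finitely many summands of $N'$. So it suffices to treat a map
$$\mathbb Z[G/H']\otimes W_1\to\mathbb Z[G/H'']\otimes W_2,\qquad W_1,W_2\in\{\mathbb Z,W\}.$$
Such a map is a sum of transfers of its matrix entries. These are $H$-maps $W_1\to W_2$, where $H$ runs over stabilizers of orbit representatives in $G/H'\times G/H''$. Transfers exist in equivariant KK-theory and induce the algebraic transfers on K-theory. So it suffices to lift $H$-maps $W_1\to W_2$ to $KK^H$. The case $\mathbb Z\to\mathbb Z$ is clear.

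*Maps $W\to W$.* The group $\hat H^0(H,\operatorname{End}W)$ is generated by the identity. So every $H$-endomorphism is a multiple of the identity plus the transfer of a $\mathbb Z$-linear map. The latter map lifts to $KK(B,B)$ by the UCT.

*Maps $\mathbb Z\to W$.* Since $H$ acts freely on vertices and edges, $KK^H(\mathbb C,P_n)=K_0(P_n)^H$ for $n=0,1$. An element of $W^H$ therefore gives a morphism $\mathbb C\to P_1$ whose composite to $P_0$ is zero. As $KK_1^H(\mathbb C,\mathbb C)=0$, its composite to $J$ is also zero. So it factors through $B$. The factorization induces the given element because $K_0(B)\to K_0(P_1)$ is injective.

*Maps $W\to\mathbb Z$.* By duality, we must show that
$$K_H^0(O)\to K^0(O)^H=H^1(\Lambda,\mathbb Z)^H$$
is onto. Represent an invariant class by an $H$-invariant real 1-cocycle, obtained by averaging. Integrating along edges gives a map $\varphi\colon\Lambda\to\mathbb R/\mathbb Z=\mathbb T$ that represents the class.

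For $h\in H$, the function $\varphi(h\,\cdot)/\varphi(\cdot)$ is a constant $\chi(h)$, and $\chi$ is a character. So $\varphi$ is an $H$-isomorphism over $\Lambda$ between the product line bundles with fibres $\mathbb C$ and $\mathbb C_\chi$. Both bundles extend over the closed cone on $\Lambda$. Their difference class in $K_H^0(\operatorname{cone}\Lambda,\Lambda)=K_H^0(O)$ is, up to sign, the required lift. ∎

### 6.3 Conclusion

Let $M$ be a countable $G$-module. By Lemma 6.3, the injection $N\to P\oplus N$ of Proposition 6.2 lifts to $KK^G$. Its cone $A_M\in\mathcal B_G$ has $K_0(A_M)\cong M$ equivariantly and $K_1(A_M)=0$. The forgetful map $K_0^G(A_M)\to M^G$ is onto, because the maps $K_0^G(A(P))\to P^G\to M^G$ are onto.

Now let $G$ act on the K-theory of a Kirchberg algebra $A$, giving modules $M_0$ and $M_1$. Meyer proved that every separable nuclear $G$-C\*-algebra is $KK^G$-equivalent to a pointwise outer action on a stable, simple, purely infinite, separable, nuclear algebra [Me, Theorem 2.1]. Apply this to a type I representative of $A_{M_0}\oplus\Sigma A_{M_1}$. We obtain an outer action on a stable Kirchberg algebra $A'$ with $K_n(A')\cong M_n$ equivariantly.

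If $A$ is stable, the Kirchberg–Phillips theorem realizes these identifications by an isomorphism $A'\cong A$. Transporting the action gives the lift.

If $A$ is unital, lift $[1_A]\in M_0^G$ to $K_0^G(A')$. Since the action is outer, $A'\rtimes G$ is simple and purely infinite [KK]. The fixed-point algebra $(A')^G$ is a full corner of it. Hence every element of $K_0^G(A')\cong K_0((A')^G)$ is the class of a nonzero invariant projection. Choose such a projection $p$ for our lift. Then $G$ acts on $pA'p$ and induces the prescribed action on $(M_0,[1_A],M_1)$. The Kirchberg–Phillips theorem again finishes the proof. ∎

**Proof of Corollary C.** A noncyclic finite 2-group contains $C_2\times C_2$ or $Q_8$. Every proper subgroup of a finite 2-group lies in a subgroup of twice its order. So a noncyclic 2-group of order at least 8 has a noncyclic subgroup of order 8, and the first assertion follows from Theorem B.

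The groups $S_4$ and $A_6$ contain the dihedral group of order 8. The groups $S_n$ for $n\le3$ and $A_n$ for $n\le5$ satisfy the hypothesis of Theorem B(2). ∎

## References

- [Ad] J. F. Adams, *Stable Homotopy and Generalised Homology*, University of Chicago Press, 1974.
- [ADS] M. Auslander, S. Ding, Ø. Solberg, Liftings and weak liftings of modules, *J. Algebra* 156 (1993).
- [AM] A. Adem, R. J. Milgram, *Cohomology of Finite Groups*, 2nd ed., Springer, 2004.
- [BDH] G. Baumslag, E. Dyer, A. Heller, The topology of discrete groups, *J. Pure Appl. Algebra* 16 (1980).
- [BH] D. J. Benson, N. Habegger, Varieties for modules and a problem of Steenrod, *J. Pure Appl. Algebra* 44 (1987).
- [BKP] D. J. Benson, A. Kumjian, N. C. Phillips, Symmetries of Kirchberg algebras, *Canad. Math. Bull.* 46 (2003); arXiv:math/0302273.
- [Br] K. S. Brown, *Cohomology of Groups*, Springer, 1982.
- [BS] S. Barlak, G. Szabó, Rokhlin actions of finite groups on UHF-absorbing C\*-algebras, *Trans. Amer. Math. Soc.* 369 (2017); arXiv:1403.7312.
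- [Bu] R.-O. Buchweitz, *Maximal Cohen–Macaulay Modules and Tate Cohomology*, Amer. Math. Soc., 2021.
- [Ca] G. Carlsson, A counterexample to a conjecture of Steenrod, *Invent. Math.* 64 (1981).
- [CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras, arXiv:2307.06480.
- [CS] J.-L. Colliot-Thélène, J.-J. Sansuc, La R-équivalence sur les tores, *Ann. Sci. École Norm. Sup.* 10 (1977).
- [DEKM] I. Dell'Ambrogio, H. Emerson, T. Kandelaki, R. Meyer, A functorial equivariant K-theory spectrum and an equivariant Lefschetz formula, arXiv:1104.3441.
- [DEM] I. Dell'Ambrogio, H. Emerson, R. Meyer, An equivariant Lefschetz fixed-point formula for correspondences, *Doc. Math.* 19 (2014).
- [DP1] M. Dadarlat, U. Pennig, Unit spectra of K-theory from strongly self-absorbing C\*-algebras, *Algebr. Geom. Topol.* 15 (2015); arXiv:1306.2583.
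- [DP2] M. Dadarlat, U. Pennig, Bundles of strongly self-absorbing C\*-algebras with a Clifford grading, arXiv:2210.16360.
- [EHS] E. Effros, D. Handelman, C.-L. Shen, Dimension groups and their affine representations, *Amer. J. Math.* 102 (1980).
- [Ga] E. Gardella, A classification theorem for amenable, strongly outer actions, arXiv:2612.11494.
- [GS] J. Gabe, G. Szabó, The dynamical Kirchberg–Phillips theorem, *Acta Math.* 232 (2024).
- [Iz] M. Izumi, Finite group actions on C\*-algebras with the Rohlin property II, *Adv. Math.* 184 (2004).
- [Ka] T. Katsura, A construction of actions on Kirchberg algebras which induce given actions on their K-groups, *J. Reine Angew. Math.* 617 (2008); arXiv:math/0608093.
- [KK] A. Kishimoto, A. Kumjian, Crossed products of Cuntz algebras by quasi-free automorphisms, *Fields Inst. Commun.* 13 (1997).
- [Lu] J. Lurie, *Higher Algebra*, 2017.
- [Me] R. Meyer, On the classification of group actions on C\*-algebras up to equivariant KK-equivalence, *Ann. K-Theory* 6 (2021).
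- [MN] R. Meyer, R. Nest, The Baum–Connes conjecture via localisation of categories, *Topology* 45 (2006).
- [Rø] M. Rørdam, *Classification of Nuclear, Simple C\*-Algebras*, Encyclopaedia Math. Sci. 126, Springer, 2002.
- [Sp] J. Spielberg, Non-cyclotomic presentations of modules and prime-order automorphisms of Kirchberg algebras, *J. Reine Angew. Math.* 613 (2007); arXiv:math/0504287.
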